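# Orthogonal triples and rational points on a $\mathbf D_4$ cubic surface over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong form of Manin's conjecture for the cubic surface $x_0(x_1+x_2+x_3)^2=x_1x_2x_3$ over every number field. The asymptotic formula has a complete polynomial main term, Peyre's leading constant and a power-saving error term. This sharpens and extends a theorem of Le Boudec.

## 1. Introduction

Let $K$ be a number field. We count the $K$-rational points of bounded height on the cubic surface $V\subset\mathbb P^3$ given by
$$x_0(x_1+x_2+x_3)^2=x_1x_2x_3 .$$
Its only singularity has type $\mathbf D_4$. The complement $U$ of its six lines is defined by $x_0x_1x_2x_3\ne0$.

Let $|\cdot|_\nu$ be the normalized absolute value of $K_\nu$. For each place $\nu$, choose $H_\nu:K_\nu^4\setminus\{0\}\to\mathbb R_{>0}$ with $H_\nu(t\mathbf x)=|t|_\nu H_\nu(\mathbf x)$. We require $H_\nu$ to be locally Lipschitz at infinite places, locally constant at finite places, and equal to $\max_i|x_i|_\nu$ for almost all $\nu$. Set
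$$H=\prod_\nu H_\nu,\qquad N_{U,H}(B)=\#\{x\in U(K):H(x)\le B\}.$$
The conjectures of Manin [FMT] and Peyre [Pe] predict that $N_{U,H}(B)\sim c_{V,H}B(\log B)^6$. Their strong form (see [Br2]) asks for all lower powers of $\log B$ and an error term $O(B^{1-\delta})$.

For $K=\mathbb Q$ and the usual height, Browning [Br1] found the order of magnitude of $N_{U,H}(B)$, using the universal torsor of Hassett and Tschinkel [HT]. Le Boudec [LB] then proved that
$$N_{U,H}(B)=c_{V,H}B(\log B)^6\bigl(1+O((\log\log B)^{-1/6})\bigr).$$
Among other cubic surfaces over $\mathbb Q$, the strong form is known for the $\mathbf E_6$ surface [BBD], and Zhao [Zh] has obtained the leading term for Cayley's surface. Over larger fields, there are asymptotic formulas for the toric cubic surface [BT, Fr] and, over imaginary quadratic fields, for the $\mathbf E_6$ surface [DF]. Frei and Pieropan [FP] developed the torsor method over arbitrary number fields. We know of no earlier asymptotic formula for $V$ when $K\neq\mathbb Q$.

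The main obstacle to a power saving is the part of the torsor described by
$$s_1^2y_1+s_2^2y_2+s_3^2y_3=ks_1s_2s_3, \tag{1.1}$$
where $k$ is small and all six variables have the same size $X$. For $K=\mathbb Q$ and $k=0$, Browning, Munshi and Wang [BMW] count all solutions with an error $O(X^3(\log X)^\varepsilon)$. We need an error $O(X^{3-c})$ for the solutions with pairwise coprime $s_i$. We turn this into a problem about triples of orthogonal vectors in a quaternary lattice. We then apply the large sieve together with a spacing estimate, a combination that goes back to Bombieri and Iwaniec [BI].

We never compute the lower order terms. Instead we show that, in every range of the torsor variables, the density of points is almost constant in one of finitely many directions. This takes the place of a hyperbola method such as that of Blomer and Brüdern [BB].

**Theorem 1.** *For every $K$ and $H$ as above, there exist $\delta>0$ and a polynomial $P$ of degree $6$ such that, as $B\to\infty$,*
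$$N_{U,H}(B)=BP(\log B)+O(B^{1-\delta}).$$
*The leading coefficient of $P$ is Peyre's constant $c_{V,H}$, given in (4.1).*

By partial summation, $\sum_{x\in U(K)}H(x)^{-s}$ continues meromorphically to $\Re s>1-\delta$, with a single pole, of order $7$, at $s=1$. Our argument does not give a numerical value for $\delta$.

Section 2 contains the analytic estimates, including the treatment of (1.1). Sections 3 and 4 deal with the torsor and the constant, and Section 5 proves Theorem 1. The letter $c$ denotes a positive constant whose value may change from line to line.

## 2. Preliminaries

### 2.1. Sizes and weights

Fix a finite set $\mathcal S$ of places containing the infinite places, those above $2$, and those where $H_\nu$ is not the maximum norm. Take it so large that the ring $\mathfrak o$ of $\mathcal S$-integers is principal. Put $\mathbf K=\prod_{\nu\in\mathcal S}K_\nu$. We give $\mathbf K$ the Haar measure for which $\mathfrak o$ has covolume $1$, and we fix an additive character $\psi$ for which $\mathfrak o$ is self-dual.

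Let $\|\cdot\|_\nu$ be the maximum norm, the Euclidean norm or the square of the Hermitian norm, according as $\nu$ is finite, real or complex. For a scalar or vector $\mathbf x$, put $N\mathbf x=\prod_{\nu\in\mathcal S}\|\mathbf x\|_\nu$. For $X>0$, let $[X]\in\mathbf K^\times$ have components $X^{1/[K:\mathbb Q]}$ at infinite places and $1$ at finite places. Thus $N[X]=X$.

Until Section 5.4, $B$ runs through a sequence tending to infinity, and all data other than $K,H,\mathcal S$ may depend on $B$. We write $A\lessapprox A'$ for $|A|\le B^{o(1)}A'$, and $A\approx A'$ if this holds in both directions. An estimate proved for all sequences is uniform, since we may choose the worst data for each $B$. We write $\mathbf x\preceq X$ if $\|\mathbf x/[X]\|_\nu\lessapprox1$ for all $\nu\in\mathcal S$, and $\mathbf x\simeq X$ if all these norms are $\approx1$.

By the unit theorem, each non-zero ideal has a generator $d$ with $|d/[Nd]|_\nu\asymp1$ for $\nu\in\mathcal S$. We fix such generators and use them for moduli, greatest common divisors and Möbius inversions. All elements of $\mathfrak o$ that we count satisfy $|x|_\nu\le B^{O(1)}$. Among such elements, a non-zero $d$ has $\lessapprox1$ divisors, units included, and $\lessapprox X/Nd$ non-zero multiples of norm at most $X$.

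A function on $\mathbf K^m$ is *tame* if:

- it is supported on $\mathbf x\preceq1$;
- at each finite place it is invariant under translation by a ball of radius $\gtrapprox1$;
- it is smooth at the infinite places, and each derivative of fixed order $\ge0$ is $\lessapprox1$.

We call $f$ tame *at scale* $(Z_1,\dots,Z_m)$ if $f([Z_1]x_1,\dots,[Z_m]x_m)$ is tame. Integration by parts shows that the Fourier transform of a tame function is tame, apart from a tail which contributes less than any fixed power of $B^{-1}$. We call such errors negligible and omit them.

A quantity is *small* if it is $O(B^{1-c})$ for some $c>0$, which may depend on the sequence. Equivalently, it is not $\gtrapprox B$ in absolute value along any subsequence. We shall often use the following principle.

> **(D)** Suppose that $\Sigma-\Sigma_T\lessapprox BT^{-c}$ uniformly for $1\le T\le B^c$. If $\Sigma_T$ is small for every choice of $T\approx1$, then $\Sigma$ is small.

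Indeed, if $|\Sigma|\gtrapprox B$ along a subsequence, then some $T\approx1$ gives $|\Sigma_T|\ge|\Sigma|/2$ there. In this situation we say that the terms of $\Sigma-\Sigma_T$ can be *discarded*. For example, we use (D) with
$$\mathbf 1_{N\gamma=1}=\sum_{\ell\mid\gamma,\ N\ell\le T}\mu(\ell)+O\bigl(B^{o(1)}\mathbf 1_{N\operatorname{rad}(\gamma)>T}\bigr). \tag{2.1}$$

### 2.2. Lattices and congruences

Let $\Lambda\subset\mathbf K^m$ be the $\mathfrak o$-span of two vectors which are independent at every place. Let $\det\Lambda$ be the value of $N$ on their exterior product, and let $\lambda=\lambda(\Lambda)$ be the minimum of $N$ on $\Lambda\setminus\{0\}$. We shall always have $\lambda\ge B^{-O(1)}$.

**Lemma 1.** *We have $\lambda^2\ll\det\Lambda$, and $\Lambda$ has a basis, called reduced, with*
$$\mathbf f_1\simeq\lambda,\qquad \mathbf f_2\simeq\det\Lambda/\lambda,\qquad \mathbf f_1\wedge\mathbf f_2\simeq\det\Lambda .$$
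*The number of non-zero vectors $\preceq1$ in $\Lambda$ is $\lessapprox1/\lambda+1/\det\Lambda$. The number of primitive ones is $\lessapprox1+1/\det\Lambda$.*

*Proof.* The first bound is Minkowski's theorem. A vector $\mathbf f_1$ attaining $\lambda$ is primitive, so it extends to a basis. Multiply both basis vectors by units to obtain the stated sizes for $\mathbf f_1$ and $\mathbf f_1\wedge\mathbf f_2$. Then reduce $\mathbf f_2$ modulo $\mathfrak o\mathbf f_1$, using the compactness of $\mathbf K/\mathfrak o$.

If $x_1\mathbf f_1+x_2\mathbf f_2\preceq1$, then $x_1\preceq1/\lambda$ and $x_2\preceq\lambda/\det\Lambda$. The case $x_2\neq0$ forces $\lambda\lessapprox1$ and gives $\lessapprox1/\det\Lambda$ vectors. The case $x_2=0$ gives $\lessapprox1/\lambda$ non-zero vectors, which are primitive only when $x_1$ is a unit. ∎

The next lemma is the analogue of the averaging argument in [LB, Section 2.2], which rests on a lemma of Heath-Brown [HB].

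**Lemma 2.** *Let $q\neq0$, let $a$ be a unit modulo $q$, and let $j\in\{1,2\}$.*

1. *For given $h,h'$, the number of $t\in(\mathfrak o/q)^\times$ with $h\equiv at^jh' \pmod q$ is $\lessapprox N\gcd(h,h',q)$. Its sum over $0<Nh\le A$ and $0<Nh'\le A'$ is $\lessapprox AA'$.*
2. *Let $(s,s')$ run over the pairs in a box of volume $Z$ centred at $0$ with $\gcd(s,s')=\gcd(ss',q)=1$. The same bounds, multiplied by $1+Z/Nq$, hold for the number of pairs with $hs^2\equiv ah's'^2\pmod q$.*

*Proof.* The congruence allows at most $N\gcd(h,h',q)$ values of $t^j$, and each comes from $\lessapprox1$ values of $t$. The sum is therefore $\lessapprox\sum_{f\mid q}Nf\cdot AA'/(Nf)^2\lessapprox AA'$. For part 2, apply Lemma 1 to each lattice $s'\equiv ts\pmod q$. ∎

**Lemma 3.** *Let $Nd\lessapprox1$.*

1. *If $f$ is tame on $\mathbf K$ at scale $Z$, its sum over a residue class modulo $d$ is $(Nd)^{-1}\int f+O(B^{o(1)})$. The error is negligible if $Z\ge B^c$.*
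2. *Let $f$ be tame at scale $(Z_1,\dots,Z_m)$ and supported on $x_i\simeq Z_i$, where $B^c\le Z_i\le B^{O(1)}$. Impose a residue class modulo $d$ and finitely many conditions of the forms $\gcd(x_i,x_j)=1$ with $i\neq j$, and $\gcd(x_i,a_i)=1$ with $a_i\neq0$. Then the sum of $f$ is*
$$\mathfrak c\int f+O(Z_1\cdots Z_mB^{-c}),$$
*where $\mathfrak c$ is the product of the local densities of these conditions.*

*Proof.* In part 1, Poisson summation gives a negligible error unless $Z\lessapprox1$. In that case both the sum and the integral are $\lessapprox1$.

For part 2, apply (2.1) to the product $\gamma$ of the greatest common divisors. The proportion of points with $N\gamma>T$ is $\lessapprox T^{-c}$. For $T\approx1$, part 1 evaluates the truncated sum and gives a partial sum of the series for $\mathfrak c$. The term indexed by $\ell$ in that series is at most $O(1)^{\omega(\ell)}N\gcd(\ell,\prod a_i)/(N\ell)^2$, so the tail is $\lessapprox T^{-1/2}$. Now apply (D), after multiplying by $B/(Z_1\cdots Z_m)$. ∎

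### 2.3. A cubic equation in six variables

The rest of Section 2 is devoted to the following estimate.

**Lemma 4.** *Let $k,d\in\mathfrak o$ with $k,d\simeq1$. Suppose that*
$$S_1S_2S_3\approx B,\qquad 1\lessapprox S_1\lessapprox S_2,S_3,\qquad Y_i:=S_1S_2S_3/S_i^2\gtrapprox1 .$$
*Let $W(s_1,s_2,s_3,y_2,y_3)$ be tame at scale $(S_1,S_2,S_3,Y_2,Y_3)$ and supported on $s_i\simeq S_i$. Assume that*
$$\int W\,ds_2\,ds_3=0 \tag{2.2}$$
*identically. Let $\Sigma$ be the sum of $W$ over the solutions of (1.1) in $\mathfrak o^6$ with pairwise coprime $s_i$ and with $(\mathbf s,\mathbf y)\equiv(\mathbf s^\circ,\mathbf y^\circ)\pmod d$. Then $\Sigma$ is small.*

Put $G=S_2S_3/S_1^2$. After passing to a subsequence, either $G\ge B^c$ or $G\approx1$.

*Proof when $G\ge B^c$.* Fix $s_1$, and put $q=s_1^2$ and $Q=S_1^2=Y_2Y_3$. The admissible pairs $(s_2,s_3)$ are the coprime pairs in the lattices
$$\Lambda_t=\{s_2\equiv ts_3 \bmod q\},\qquad t\in(\mathfrak o/q)^\times .$$
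For such a pair, (1.1) is soluble in $y_1$ exactly when $t^2y_2+y_3\equiv ks_1t\pmod q$. Let $\vartheta(t)$ count the solutions of this congruence with $y_i\preceq Y_i$.

Divide the coordinates of the corresponding homogeneous lattice by $[Y_2]$ and $[Y_3]$, and let $\lambda'(t)$ be its minimum. Its determinant is $\approx1$, so $\vartheta(t)\lessapprox1+1/\lambda'(t)$. Its non-zero vectors on the axes have norm $\gtrapprox\min(Y_2,Y_3)\gtrapprox1$. By Lemma 2, other vectors of norm at most $\lambda$ occur for $\lessapprox\lambda^2Q$ values of $t$. A dyadic decomposition gives
$$\sum_t\vartheta(t)^2\lessapprox Q. \tag{2.3}$$

Similarly, divide the coordinates of $\Lambda_t$ by $[S_2]$ and $[S_3]$, and let $\lambda(t)$ be the minimum. The determinant is $\approx1/G$. Since $Y_i\gtrapprox1$, we have $G\lessapprox\min(S_2,S_3)^2$. Non-zero vectors on the axes therefore have norm $\gtrapprox\min(S_2,S_3)/G\gtrapprox G^{-1/2}$. By Lemma 2, the inequality $\lambda(t)\le G^{-3/4}$ holds for $\lessapprox QG^{-1/2}$ values of $t$.

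For fixed $t,y_2,y_3$, we claim that the sum over $(s_2,s_3)$ is $\lessapprox\min(G,1/\lambda(t))$. The first bound follows from Lemma 1.

For the second, note that $y_1$ is an integral quadratic form on $\Lambda_t$. On any sublattice $\Lambda'$, the congruence conditions are thus periodic modulo $d\Lambda'$. Use a reduced basis of $\Lambda'$ and apply Lemma 3(1) twice. By (2.2), the sum over $\Lambda'$ is $\lessapprox1+1/\lambda(\Lambda')$. It is empty unless $\lambda(\Lambda')\lessapprox1$, so the term $1$ may be dropped.

Now detect coprimality by Möbius inversion. For squarefree $\ell$, put $\ell'=\ell/\gcd(\ell,q)$. Then $\Lambda_t\cap\ell\mathfrak o^2\subset\ell'\Lambda_t$, so this sublattice has minimum at least $N\ell'\cdot\lambda(t)$. Summing over $\ell$ proves the claim.

By (2.3) and Cauchy's inequality,
$$\Sigma\lessapprox S_1\Bigl(QG^{3/4}+G\,(Q\cdot QG^{-1/2})^{1/2}\Bigr)\lessapprox BG^{-1/4}. \qquad ∎$$

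### 2.4. Orthogonal triples

We now suppose that $G\approx1$. Then $S_i\approx Y_i\approx X$, and we set
$$X=B^{1/3},\qquad M=X^{1/2}.$$
Write $s=s_1s_2s_3$ and $\mathbf q=(s_1^2,s_2^2,s_3^2)$. We may assume that $(\mathbf s^\circ,\mathbf y^\circ)$ solves (1.1) modulo $d$. Poisson summation on the plane $\mathbf q\cdot\mathbf y=ks$ gives
$$\Sigma=\frac1{(Nd)^{2}}\sum_{\mathbf s}\ \sum_{\mathbf m\in\mathfrak o^3/\mathfrak o\mathbf q}\ \int W\,\psi\Bigl(\frac{\mathbf m\cdot(\mathbf y^\circ-\mathbf y)}d\Bigr)\frac{dy_2\,dy_3}{(Ns_1)^2}.$$
Put $\mathbf n=\mathbf q\times\mathbf m$ and, for $\alpha\in\mathfrak o$, put $r=m_1s_2s_3-\alpha s_1$. On the plane we have
$$\mathbf m\cdot\mathbf y=k\alpha+\frac{kr}{s_1}+\frac{n_3y_2-n_2y_3}{s_1^2}.$$
Fix a tame function $\rho$ whose translates by $\mathfrak o$ sum to $1$, and insert $1=\sum_\alpha\rho(r/s_1)$. We obtain
$$(Nd)^2\,\Sigma=\sum_{\mathbf s}\ \sum_{(\mathbf m,\alpha)\in\mathfrak o^4/\mathfrak o(\mathbf q,s)}\psi\Bigl(\frac{\mathbf m\cdot\mathbf y^\circ-k\alpha}{d}\Bigr)\,\Omega(\mathbf s,n_2,n_3,r), \tag{2.4}$$
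where
$$\Omega=\rho\Bigl(\frac r{s_1}\Bigr)\psi\Bigl(\frac{-kr}{ds_1}\Bigr)\int W\,\psi\Bigl(\frac{n_2y_3-n_3y_2}{ds_1^2}\Bigr)\frac{dy_2\,dy_3}{(Ns_1)^2}.$$
After a smooth truncation in $n_2$ and $n_3$, the function $\Omega$ is tame at scale $X$ in all six variables. By (2.2),
$$\int\Omega\,ds_2\,ds_3=0. \tag{2.5}$$

The terms with $\mathbf n=0$ make up the frequency $\mathbf m=0$. Their sum is small by (2.2) and Lemma 3(2). Since $\mathbf q\cdot\mathbf n=0$ and $n_2,n_3\preceq X$, the vanishing of $n_2$ or $n_3$ forces $\mathbf n=0$. We may therefore impose $n_3\ne0$, which implies $n_2\neq0$.

Write the elements of $\mathfrak o^4$ as $\mathbf v=(\mathbf a,\mathbf b)$ with $\mathbf a,\mathbf b\in\mathfrak o^2$. Consider the unimodular symmetric form
$$\langle\mathbf v,\mathbf v'\rangle=\mathbf a\wedge\mathbf b'+\mathbf a'\wedge\mathbf b .$$
A *triple* will mean three pairwise orthogonal vectors $\mathbf v_i=(\mathbf a_i,\mathbf b_i)$. The group $\mathrm{SL}_2(\mathfrak o)$ acts on triples and preserves the quantities
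$$s_1=\mathbf b_2\wedge\mathbf b_3,\quad s_2=\mathbf b_3\wedge\mathbf b_1,\quad s_3=\mathbf b_1\wedge\mathbf b_2,\quad n_i=\mathbf a_i\wedge\mathbf b_i,\quad r=\mathbf a_3\wedge\mathbf b_2. \tag{2.6}$$
We call a triple *coprime* if its $s_i$ are non-zero and pairwise coprime. Its vectors $\mathbf b_i$ are then primitive.

**Lemma 5.** *The data $(\mathbf s,\mathbf m,\alpha)$, with $s_i$ non-zero and pairwise coprime and $(\mathbf m,\alpha)$ taken modulo $(\mathbf q,s)$, correspond bijectively to the orbits of coprime triples. The correspondence respects $\mathbf s,\mathbf n,r$. The character in (2.4), multiplied by the indicator of $\mathbf s\equiv\mathbf s^\circ \pmod d$, depends only on the triple modulo $d$.*

*Proof.* As $\mathbf s$ is primitive, it is the cross product of a basis of $\{\mathbf x\in\mathfrak o^3:\mathbf s\cdot\mathbf x=0\}$. So the $\mathbf b_i$ exist and are unique up to the free action of $\mathrm{SL}_2(\mathfrak o)$. For $\{i,j,l\}=\{1,2,3\}$, put
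$$\mathbf a_i=m_js_l\mathbf b_j+m_ls_j\mathbf b_l+\alpha\mathbf b_i. \tag{2.7}$$
Expanding shows that this defines a triple with $\mathbf n=\mathbf q\times\mathbf m$ and $r=m_1s_2s_3-\alpha s_1$. Since $\sum s_i\mathbf b_i=0$, the kernel of the linear map (2.7) is $\mathfrak o(\mathbf q,s)$.

Conversely, for any triple the vector $\sum s_i\mathbf v_i=(\ast,0)$ is isotropic, so $\mathbf q\cdot\mathbf n=0$. Hence $\mathbf n=\mathbf q\times\mathbf m$ for some $\mathbf m\in\mathfrak o^3$. After subtracting (2.7), we have $\mathbf a_i=\alpha_i\mathbf b_i$ with $\alpha_i\in\mathfrak o$, and orthogonality makes the $\alpha_i$ equal. This proves surjectivity.

In particular, the image of (2.7) is saturated in $\mathfrak o^6$. The triple modulo $d$ therefore determines $(\mathbf m,\alpha)$ modulo $d$ and $(\mathbf q,s)$. This gives the last assertion. ∎

We must thus show that $\sum\phi\,\Omega$ is small. Here the sum is over the orbits of coprime triples with $n_3\neq0$, and $\phi$ is a function modulo $d$ with $|\phi|\le1$. All triples below lie in the support of $\Omega$.

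**Lemma 6.** *The number of these orbits with $N\gcd(n_2,n_3)>T$, or with $Nn_3\le X/T$, is $\lessapprox B/T$. The number for which $(\mathbf v_2,\mathbf v_3)$ lies in a given set of $\lessapprox B/T$ orbits of pairs is $\lessapprox BT^{-1/2}$.*

*Proof.* Each $(\mathbf s,\mathbf n)$ comes from $\lessapprox1$ orbits. By Lemma 2 with modulus $s_1^2$, each $(s_1,n_2,n_3)$ comes from $\lessapprox N\gcd(n_2,n_3,s_1^2)$ orbits. Summing gives the first assertion. For the second, separate the orbits according as $N\gcd(n_2,n_3)$ exceeds $T^{1/2}$ or not. ∎

By (D), we may assume that $n_3\simeq X$.

View $\mathbf v_3$ as the matrix with columns $\mathbf a_3,\mathbf b_3$. Its orbit is determined by $n_3$ and its row lattice. The number of orbits whose row lattice has minimum at most $M/T$ is $\lessapprox X^2/T^2$. Indeed, there are $\lessapprox X/T^2$ choices for the first vector of a reduced basis. If this vector has content $f$, there are $\lessapprox X/Nf$ choices for $n_3$, and then at most $Nf$ lattices.

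Each $\mathbf v_3$ allows $\lessapprox X$ vectors $\mathbf v_2$. To see this, fix $s_1$. Then $\mathbf b_2$ is determined modulo $\mathbf b_3$, and the condition $r\preceq X$ leaves $\lessapprox1$ choices. Orthogonality determines $\mathbf a_2$ modulo $\mathbf b_3$, and the condition $n_2\preceq X$ leaves $\lessapprox1$ choices.

By Lemma 6, the orbits just counted can be discarded. In each remaining orbit of vectors $\mathbf v_3$, Lemma 1 provides a representative $\mathbf v_3\preceq M$. We fix it, and sum over all $\mathbf v_1,\mathbf v_2$. Solving (2.6) and the orthogonality relations successively for $\mathbf b_2,\mathbf b_1,\mathbf a_2,\mathbf a_1$ shows that
$$\mathbf v_i\simeq M,\qquad \mathbf b_i\simeq M\qquad(i=1,2,3). \tag{2.8}$$
This also holds when $\mathbf v_1,\mathbf v_2$ have coordinates in $\mathbf K$.

### 2.5. Auxiliary planes

A *plane* is a saturated submodule $\Pi\subset\mathfrak o^4$ of rank $2$. Put $L=\mathbf v_3^\perp\cap\mathfrak o^4$. We decompose the sum according to the planes with $\mathbf v_2\in\Pi\subset L$, using an identity in the spirit of the delta symbol of [DFI].

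The module $L/\mathfrak o\mathbf v_2$ is self-dual for the alternating form defined by
$$\det(\mathbf v_2,\mathbf p,\mathbf p',\mathbf x)=\{\mathbf p,\mathbf p'\}\,\langle\mathbf v_3,\mathbf x\rangle .$$
Give its $\mathbf K$-span the norms $\|\mathbf v_2\wedge\mathbf p/[M]\|_\nu$, and identify this span isometrically with $\mathbf K^2$. The alternating form becomes $\varsigma\det$, where
$$|\varsigma|_\nu^{-1}=\|\mathbf v_2/[M]\|_\nu\,\|\mathbf v_3/[M]\|_\nu\approx1 .$$
Fix a tame function $f_0$ on $\mathbf K^2$, radial at each place, with $f_0(0)=0$ and $\int f_0=1$. Let $\hat f_0$ be its Fourier transform for the form $\det$. The transform of $f=f_0/N\varsigma$ for the form $\varsigma\det$ is $\hat f(\mathbf p)=\hat f_0(\varsigma\mathbf p)$.

Poisson summation gives $\sum_{\mathbf p\ne0}(f-\hat f)(\mathbf p)=1$. Grouping the vectors by lines, we get
$$1=\sum_{\mathbf v_2\in\Pi\subset L}\chi(\Pi),\qquad \chi(\Pi)=\sum_{j\in\mathfrak o\setminus\{0\}}(f-\hat f)(j\mathbf p_\Pi), \tag{2.9}$$
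where $\mathbf p_\Pi$ generates $\Pi/\mathfrak o\mathbf v_2$. We record three properties of this identity.

- By Fourier inversion, $f-\hat f$ has integral zero on each line through $0$. So Lemma 3(1) gives $\chi\lessapprox1$.
- Up to a negligible error, only planes with $\det\Pi\lessapprox M$ occur. By Lemma 1, there are $\lessapprox1$ of them for each primitive pair $(\mathbf v_2,\mathbf v_3)$.
- For fixed $\Pi$ and $\mathbf v_3$, the weight $\chi$ depends only on the norms $\|\mathbf v_2\|_\nu$. If $\det\Pi\approx M$, its derivatives with respect to $\mathbf v_2/[M]$ are $\lessapprox1$ in the range (2.8).

Insert (2.9) into the sum. For each plane choose a reduced basis $\mathbf f_1,\mathbf f_2$, and put $g=(\langle\mathbf f_i,\mathbf f_j\rangle)$ and $\Delta=\det g$. Let $\Gamma\subset\mathfrak o^2$ be the image of $L$ under the map $\mathbf v\mapsto(\langle\mathbf v,\mathbf f_i\rangle)_i$. Define $e$ by $e\mathfrak o=\langle\mathbf v_3,\Pi^\perp\rangle$. Then
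$$\mathfrak o^2/\Gamma\cong\mathfrak o^4/(L+\Pi^\perp)\cong\mathfrak o/e .$$
Also $e\mid\Delta$, because $g\mathfrak o^2\subset\Gamma$.

We now use Lemma 6 and (D) to discard four kinds of pairs $(\Pi,\mathbf v_3)$, one after the other.

**(a) $\lambda(\Pi)\le M^{1/2}/T$.** Suppose that $\lambda(\Pi)\asymp F_1$ and $\det\Pi\asymp F_1F_2$. There are $\lessapprox F_1^5F_2^3$ such planes, since each has $\gg F_2/F_1$ bases $(\mathbf f_1,\mathbf f_2+j\mathbf f_1)$ of the same size. As $\det\Pi^\perp=\det\Pi$, Lemma 1 allows $\lessapprox(M^2/F_1F_2)^2$ pairs $(\mathbf v_2,\mathbf v_3)$ for each plane. The total is $\lessapprox M^5F_1^2\lessapprox B/T^2$.

We may therefore assume that $\mathbf f_i\simeq M^{1/2}$ and $\det\Pi\approx M$. There remain $\lessapprox M^4$ planes, each with $\lessapprox M$ choices of $\mathbf v_2$ and $\lessapprox M$ choices of $\mathbf v_3$.

**(b) $N\Delta\le X/T$.** In this case $|\Delta/[X]|_\nu\le T^{-1/\#\mathcal S}$ at some place. After multiplication by a unit, a fundamental domain for $\mathbf K/\mathfrak o$ has size $O(B^{-c})$ relative to $[M^{1/2}]$ at every place. The number of bases is therefore bounded by the volume of a sublevel set of the non-zero polynomial $\Delta$. This volume is $\lessapprox M^4T^{-c}$. We may assume that $\Delta\simeq X$, and hence that $g^{-1}\preceq1/M$.

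**(c) The content of $g$ has norm greater than $T$.** The discriminant modules of $\Pi$ and $\Pi^\perp$ are both isomorphic to $\mathfrak o^4/(\Pi\oplus\Pi^\perp)$. Their Gram matrices thus have the same content. It divides $n_2$ and $n_3$, so the first part of Lemma 6 applies.

**(d) $Ne>T$.** For a given divisor $e$ of $\Delta$, the vector $\mathbf v_3$ lies in $\{\mathbf v\in\Pi^\perp:\langle\mathbf v,\Pi^\perp\rangle\subset e\mathfrak o\}$. After step (c), this sublattice has index $\gtrapprox Ne$. Each plane therefore allows $\lessapprox1+M/T$ such primitive vectors $\mathbf v_3$. We may assume that $e\simeq1$.

We call a surviving pair $(\Pi,\mathbf v_3)$, with $\mathbf b_3$ primitive, a *configuration*. There are $\lessapprox M^5$ configurations.

Next we weaken the condition that the triple is coprime to the condition that $\mathbf v_1$ and $\mathbf v_2$ are primitive. We apply (2.1) with $\gamma=\prod_{i<j}\gcd(s_i,s_j)$.

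Every prime factor $\mathfrak p$ of $\gamma$ divides $\mathbf b_1$, $\mathbf b_2$ or $\gcd(n_3,s_1)$. Indeed, if no $\mathbf b_i$ vanishes modulo $\mathfrak p$, then $\mathbf b_i\equiv\beta_i\mathbf b_3$ with units $\beta_i$, so $\mathfrak p\mid s_1$. By orthogonality, any two of the three numbers $(\mathbf a_i\wedge\mathbf b_3)/\beta_i$ have sum zero modulo $\mathfrak p$. All three therefore vanish, and $\mathfrak p\mid n_3$.

For $i=1,2$, let $\kappa_i$ be the content of $\mathbf v_i\wedge\mathbf v_3$. By Lemma 1, the pair $(\mathbf v_i,\mathbf v_3)$ has $\lessapprox N\kappa_i$ primitive completions to a triple. Since $\mathbf v_3$ is a multiple of $\mathbf v_i$ modulo $\kappa_i$, we have
$$\kappa_i\mid\gcd(n_3,\mathbf b_i\wedge\mathbf b_3),\qquad \kappa_2\mid e .$$
By (2.8), a vector $\preceq M$ in $\mathfrak o^2$ is determined up to $\lessapprox1$ choices by its exterior product with $\mathbf b_3$. So $(\mathbf b_3,n_3,\mathbf b_i\wedge\mathbf b_3)$ determines $(\mathbf v_i,\mathbf v_3)$ up to $\lessapprox1$ choices.

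The triples in which the content of $\mathbf b_i$ has norm greater than $T$ therefore number
$$\lessapprox\sum_{\mathbf b_i,\mathbf b_3}\sum_{n_3}N\gcd(n_3,\mathbf b_i\wedge\mathbf b_3)\lessapprox B/T .$$
Those with $N\gcd(n_3,s_1)>T$ also number $\lessapprox B/T$, because $N\kappa_2\lessapprox1$. Hence the error term in (2.1) can be discarded.

Absorbing the condition $\ell\mid\gamma$ into $\phi$ and $d$, we are left to show that
$$\Sigma'=\sum_{(\Pi,\mathbf v_3)}\ \sum_{\substack{\mathbf v_2\in\Pi\\ \text{primitive}}}\ \sum_{\substack{\mathbf v_1\in L\cap\mathbf v_2^\perp\\ \text{primitive}}}\phi\,\chi\,\Omega \tag{2.10}$$
is small, the outer sum being over configurations.

### 2.6. The large sieve

Given a configuration, define $\mathbf w$ by $e\langle\mathbf w,\mathbf x\rangle=\det(\mathbf f_1,\mathbf f_2,\mathbf v_3,\mathbf x)$. Since $\mathfrak o^4/\Pi$ is dual to $\Pi^\perp$, the content of $\mathbf f_1\wedge\mathbf f_2\wedge\mathbf v_3$ is $e$. So $\mathbf w$ is primitive and generates the kernel of $L\to\Gamma$. Taking Gram determinants, we find that
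$$\mathbf w\preceq M^2,\qquad \langle\mathbf w,\mathbf w\rangle=2n_3\Delta/e^2\simeq M^4. \tag{2.11}$$
For $\boldsymbol\gamma\in\mathbf K^2$, let $\boldsymbol\gamma^*$ be the vector in the span of $\Pi$ with $\langle\boldsymbol\gamma^*,\mathbf f_i\rangle=\gamma_i$. As $\Gamma$ is free, we can fix $\boldsymbol\theta\in K^2$ such that
$$L=\{\boldsymbol\gamma^*+(\boldsymbol\theta\cdot\boldsymbol\gamma+l)\mathbf w:\ \boldsymbol\gamma\in\Gamma,\ l\in\mathfrak o\}. \tag{2.12}$$
Because $\Pi$ is saturated,
$$\{\boldsymbol\gamma\in\Gamma:\boldsymbol\theta\cdot\boldsymbol\gamma\in\mathfrak o\}=g\mathfrak o^2. \tag{2.13}$$
In particular $g\boldsymbol\theta\in\mathfrak o^2$, and so $\Delta\boldsymbol\theta\in\mathfrak o^2$. The symmetry of $g$ prevents the points $\boldsymbol\theta$ from clustering.

**Lemma 7.** *Fix a configuration. The number of configurations with $\boldsymbol\theta'-\boldsymbol\theta\preceq M^{-5/2}$ modulo $\mathfrak o^2$ is $\lessapprox M^{3/4}$.*

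*Proof.* The rows of $g'$ lie in the set $\mathcal A$ of $\mathbf p\in\mathfrak o^2$ such that $\mathbf p\preceq M$ and $\mathbf p\cdot\boldsymbol\theta\preceq M^{-3/2}$ modulo $\mathfrak o$.

On $\mathcal A+\mathcal A$, the class of $\mathbf p\cdot\boldsymbol\theta$ in $\Delta^{-1}\mathfrak o/\mathfrak o$ takes $\lessapprox M^{1/2}$ values. By (2.13), two vectors with the same value differ by an element of $e^{-1}g\mathfrak o^2$. There are $\lessapprox1$ such elements $\preceq M$. Hence
$$\#\mathcal A\le\#(\mathcal A+\mathcal A)\lessapprox M^{1/2}.$$
Let $A_i$ be the largest number of points of $\mathcal A$ on a line parallel to the $i$-th axis. Then $A_1A_2\le\#(\mathcal A+\mathcal A)$. Either row of a symmetric matrix fixes one entry of the other row. So the number of matrices $g'$ is at most
$$\#\mathcal A\cdot\min(A_1,A_2)\lessapprox M^{3/4}.$$
Each $g'$ determines $\boldsymbol\theta'$ modulo $\mathfrak o^2$, since $g'\boldsymbol\theta'\in\mathfrak o^2$ and $g'\preceq M$. There are $\lessapprox1$ choices for $\Gamma'$.

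It remains to show that $g$, $\Gamma$ and the class of $\boldsymbol\theta$ determine a configuration up to $\lessapprox1$ choices. By (2.13), we have $\boldsymbol\theta\cdot\Gamma+\mathfrak o=(e/\Delta)\mathfrak o$. So $L$ contains $\boldsymbol\gamma^*+(e/\Delta)\mathbf w$ for some $\boldsymbol\gamma$ depending only on these data. Pairing this vector with itself gives
$$\boldsymbol\gamma\cdot g^{-1}\boldsymbol\gamma+2n_3/\Delta\in\mathfrak o .$$
This determines $n_3$ modulo $\Delta$, and leaves $\lessapprox1$ choices for $n_3$.

Fix one configuration with given $g,\Gamma,\boldsymbol\theta,n_3$. Any other is its image under the isometry $\sigma$ of $K^4$ sending $\mathbf f_i,\mathbf w,\mathbf v_3$ to $\mathbf f_i',\mathbf w',\mathbf v_3'$. We have $\sigma L=L'$ by (2.12). Decomposing a vector orthogonally along $\Pi$, $\mathbf w$ and $\mathbf v_3$, and using (2.11), shows that $\sigma\preceq1$.

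We count the lattices $\sigma^{-1}\mathfrak o^4$ by the usual gluing argument (see [Ni]). Each is unimodular and contains $\mathbf v_3$ as a primitive vector with orthogonal complement $L$. It therefore equals $L+\mathfrak o(\boldsymbol\zeta+\mathbf v_3/2n_3)$, where $\boldsymbol\zeta$ lies in the dual lattice $L^\vee$ and
$$\langle\boldsymbol\zeta,\boldsymbol\zeta\rangle\equiv-1/2n_3\pmod{\mathfrak o}.$$
The class $\boldsymbol\zeta_0$ belonging to $\mathfrak o^4$ generates $L^\vee/L\cong\mathfrak o/n_3$. Thus $\boldsymbol\zeta\equiv a\boldsymbol\zeta_0$ with $a^2\equiv1\pmod{n_3}$, which allows $\lessapprox1$ lattices. Two isometries giving the same lattice differ by a matrix $\preceq1$ in $\mathrm{GL}_4(\mathfrak o)$, and there are $\lessapprox1$ such matrices. ∎

*End of the proof of Lemma 4.* In (2.10), write $\mathbf v_2=z_2\mathbf f_1-z_1\mathbf f_2$ with $\mathbf z$ primitive. Remove the primitivity of $\mathbf v_1$ by Möbius inversion, with variable $\ell$. By (2.12),
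$$\mathbf v_1=\ell j\,\mathbf z^*+\ell(j\,\boldsymbol\theta\cdot\mathbf z+l)\mathbf w,\qquad j,l\in\mathfrak o,\quad j\mathbf z\in\Gamma .$$
Let $F(\mathbf z,x,t)$ be the value of $\chi\Omega$ at $\mathbf v_1=x\mathbf z^*+t\mathbf w$. By (2.8) and (2.11), it is tame at scale $(M^{1/2},M^{1/2},M,M^{-1})$. For fixed $\mathbf z$, the map $(x,t)\mapsto(s_2,s_3)$ is a linear automorphism. So (2.5) gives $\int F\,dx\,dt=0$.

The terms with $j=0$ vanish, since $\ell l\preceq1/M$ would force $\mathbf v_1=0$. Hence $N\ell\lessapprox M$.

Fix $e$, put $D=de$, and fix the classes of $\mathbf z,j,l$ modulo $D$. There are $\lessapprox1$ choices in all. For each $\ell$, the factor $\phi$ and the condition $j\mathbf z\in\Gamma$ now depend only on the configuration. Poisson summation over $l\equiv l_0\pmod D$ turns the sum of $F$ into
$$\frac1{N(D\ell)}\sum_{\mathbf z}\sum_{j\ne0}\sum_{h\in\mathfrak o}\hat F\Bigl(\mathbf z,\ell j,\frac h{D\ell}\Bigr)\,\psi\Bigl(\frac{hl_0+hj\,\boldsymbol\theta\cdot\mathbf z}{D}\Bigr),$$
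where $\hat F$ is the Fourier transform in the last variable.

For $h=0$, Lemma 3(1) shows that the sum over $j$ is $\lessapprox1/M$. After summing over $\mathbf z$, $\ell$ and the configurations, these terms contribute $\lessapprox M^5$.

The other terms have $\mathbf z\preceq M^{1/2}$, $j\preceq M/N\ell$ and $h\preceq MN\ell$. The function $M\hat F$ is tame at the corresponding scales. Fourier inversion separates its variables, against a measure dominated by one of mass $\lessapprox1$ which does not depend on the configuration. The contribution of each $\ell$ is thus bounded by an average of expressions
$$\frac{B^{o(1)}}{MN\ell}\sum_{(\Pi,\mathbf v_3)}\Bigl|\sum_{\mathbf k\preceq M^{5/2}}a(\mathbf k)\,\psi(\mathbf k\cdot\boldsymbol\theta/D)\Bigr|,$$
where $\mathbf k=hj\mathbf z$ and the coefficients $a(\mathbf k)$ are independent of the configuration. There are $\lessapprox M^3$ choices of $(h,j,\mathbf z)$, so the divisor bound gives $\sum|a(\mathbf k)|^2\lessapprox M^3$.

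The large sieve now yields
$$\sum_{(\Pi,\mathbf v_3)}\Bigl|\sum_{\mathbf k}a(\mathbf k)\,\psi(\mathbf k\cdot\boldsymbol\theta/D)\Bigr|^2\lessapprox M^{5}\cdot M^{3/4}\cdot M^3 .$$
To verify this, pass to the dual inequality and majorize the range of $\mathbf k$ by a tame weight. By Poisson summation, the resulting kernel is $\lessapprox M^5$, and it is negligible outside the pairs counted in Lemma 7.

Finally, Cauchy's inequality gives
$$\Sigma'\lessapprox M^5+M^{-1}\bigl(M^5\cdot M^{35/4}\bigr)^{1/2}\lessapprox M^{6-1/8}.$$
Since $B=M^6$, this is small. ∎

## 3. The universal torsor

We use the torsor of [HT], with coordinates
$$\boldsymbol\eta=(\eta_1,\dots,\eta_{10})=(s_0,u_1,u_2,u_3,s_1,s_2,s_3,y_1,y_2,y_3).$$
Put $u=u_1u_2u_3$, $s=s_1s_2s_3$ and $q_i=u_is_i^2$. Let $\mathcal T_1$ be the set of $\boldsymbol\eta\in(\mathfrak o\setminus\{0\})^{10}$ such that
$$q_1y_1+q_2y_2+q_3y_3=s_0us \tag{3.1}$$
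and
$$\gcd(s_0,s)=1,\qquad\gcd(q_i,q_j)=1\quad(i\ne j). \tag{3.2}$$
Let $\mathcal T\subset\mathcal T_1$ be the subset on which $\gcd(y_i,s_0us/s_i)=1$ for each $i$. Define
$$x_0=y_1y_2y_3,\qquad x_i=s_0^2uq_iy_i,\qquad x_4=s_0^3u^2s,\qquad \xi_i=x_i/x_4\qquad(1\le i\le3),$$
and $\mathbf x=(x_0,\dots,x_3)$. Then $x_0x_4^2=x_1x_2x_3$, and (3.1) says that $x_4=x_1+x_2+x_3$.

The group $(\mathfrak o^\times)^7$ acts freely on $\mathcal T$. It multiplies the first seven coordinates and leaves the $\xi_i$ fixed. For $\mathfrak o=\mathbb Z$, the following parametrization is that of [Br1] and [LB, Section 3].

**Lemma 8.** *A point of $\mathcal T_1$ lies in $\mathcal T$ if and only if $\mathbf x$ is primitive. The map $\boldsymbol\eta\mapsto\mathbf x$ induces a bijection $\mathcal T/(\mathfrak o^\times)^7\to U(K)$. The same holds over each completion $\mathcal O_\mathfrak p$.*

*Proof.* Given (3.1), the conditions defining $\mathcal T$ say that the coordinates divisible by any one prime belong to one of the sets
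$$\{s_0,u_i\},\qquad\{u_i,s_i\},\qquad\{s_i,y_i\},\qquad\{y_i,y_j\}.$$
On $\mathcal T$, the vector $(q_iy_i)_i$ is therefore primitive, and so is $\mathbf x$. Conversely, by (3.1), a prime dividing both $y_i$ and $s_0us/s_i$ divides $\mathbf x$.

Projection to $(x_1:x_2:x_3)$ identifies $U(K)$ with the set of primitive $(m_1,m_2,m_3)$, modulo units, such that $m_1m_2m_3m_4\neq0$. Here $m_4=m_1+m_2+m_3$. We must solve $m_i=q_iy_i$ and $m_4=s_0us$.

A prime not dividing $m_4$ can only go into the $y_i$. A prime dividing $m_4$ divides at most one of $m_1,m_2,m_3$, say $m_i$. Its pair of exponents in $(m_4,m_i)$ is uniquely a non-negative integral combination of two consecutive vectors in the list $(1,0),(1,1),(1,2),(0,1)$. The coefficients are its exponents in $s_0,u_i,s_i,y_i$. This gives existence, and uniqueness up to units. ∎

## 4. Calculation of Peyre's constant

Let $\rho_K$ be the residue of $\zeta_K$ at $1$, and let $d_K$ be the discriminant of $K$. Give $K_\nu$ Lebesgue measure if $\nu$ is real, twice Lebesgue measure if $\nu$ is complex, and the measure with $\operatorname{vol}\mathcal O_\nu=1$ if $\nu$ is finite.

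The open set $x_4\neq0$ of $V$ is the affine plane $\xi_1+\xi_2+\xi_3=1$, with Leray form $d\xi_2\,d\xi_3$. The minimal desingularization $\widetilde V$ is split and has Picard rank $7$. So the constant of [Pe] is
$$c_{V,H}=\frac{\alpha(\widetilde V)\rho_K^7}{|d_K|}\prod_{\nu\mid\infty}\omega_\nu\prod_{\mathfrak p}\Bigl(1-\frac1{N\mathfrak p}\Bigr)^7\omega_\mathfrak p,\qquad \omega_\nu=\int_{K_\nu^2}\frac{d\xi_2\,d\xi_3}{H_\nu(\xi_1\xi_2\xi_3,\xi_1,\xi_2,\xi_3)}. \tag{4.1}$$
We now express its factors in terms of the torsor.

Let $\mathfrak a$ be the seven-dimensional space of gradings $\mathbf t\in\mathbb R^{10}$ of the coordinates which make (3.1) homogeneous. The monomials $x_0,\dots,x_4$ then have the common degree
$$\deg\mathbf t=3t_1+2(t_2+t_3+t_4)+t_5+t_6+t_7=t_8+t_9+t_{10}.$$
Let $\mathcal P$ be the polytope of $\mathbf t\in\mathfrak a$ with $\deg\mathbf t=1$ and all $t_j\ge0$. On the level sets of $\deg$ we use the measure $d\mathbf t=dt_1\cdots dt_6$. The ten coordinates correspond to generators of the effective cone, and the first seven to a basis of the Picard group [HT]. Hence $\operatorname{vol}\mathcal P=\alpha(\widetilde V)$. This equals $1/23040$ by [LB, Section 4].

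On the solutions of (3.1) over $\mathbf K$ we use the Leray measure
$$d\varpi=\frac{d\eta_1\cdots d\eta_7\,dy_2\,dy_3}{Nq_1}=Nx_4\;d\xi_2\,d\xi_3\prod_{j=1}^7\frac{d\eta_j}{N\eta_j}. \tag{4.2}$$
For $\mathfrak p\notin\mathcal S$, let $\sigma_\mathfrak p$ be $(N\mathfrak p)^{-9}$ times the number of solutions of (3.1) modulo $\mathfrak p$ that satisfy the coprimality conditions of $\mathcal T$. These are smooth points, since some $q_i$ is a unit. By Lemma 8 and the $\mathfrak p$-adic form of (4.2),
$$\sigma_\mathfrak p=(1-1/N\mathfrak p)^7\omega_\mathfrak p .$$
Sorting the solutions by their vanishing coordinates gives $\omega_\mathfrak p=1+7/N\mathfrak p+1/(N\mathfrak p)^2$. Put $\mathfrak S=\prod_{\mathfrak p\notin\mathcal S}\sigma_\mathfrak p$.

By the unit theorem, there is a function $\Phi\ge0$ on $\mathbf K^\times$ with the following properties. It is smooth at infinite places and locally constant at finite places. It is invariant under $[\mathbb R_{>0}]$ and compactly supported modulo this group. Finally, $\sum_{\epsilon\in\mathfrak o^\times}\Phi(\epsilon x)=1$. For test functions $f$ we then have
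$$\int\Phi(x)f(Nx)\,dx=\kappa\int_0^\infty f(t)\,dt,\qquad\kappa=\rho_K\prod_{\mathfrak p\in\mathcal S}\Bigl(1-\frac1{N\mathfrak p}\Bigr). \tag{4.3}$$
Indeed, the identity holds with some constant by homogeneity. The constant is the density of the ideals of $\mathfrak o$, because $\sum_{x\in\mathfrak o\setminus\{0\}}\Phi(x)f(Nx/X)$ is a sum over these ideals.

Write $H_{\mathcal S}=\prod_{\nu\in\mathcal S}H_\nu$. Our measure on $\mathbf K$ is $|d_K|^{-1/2}$ times the product measure. Thus
$$c_{V,H}=\operatorname{vol}(\mathcal P)\,\mathfrak S\,\kappa^7\int_{\mathbf K^2}\frac{d\xi_2\,d\xi_3}{H_{\mathcal S}(\xi_1\xi_2\xi_3,\xi_1,\xi_2,\xi_3)}. \tag{4.4}$$

## 5. Proof of the main theorem

### 5.1. Restriction of the domain

We first show that few points are close to the lines. Over $\mathbb Q$, estimates of this kind go back to [Br1].

**Lemma 9.** *For $T\gg1$, the number of points of $U(K)$ with $H(x)\le B$ whose primitive coordinates satisfy $N(x_0x_4)\le B^2/T$ is $\lessapprox BT^{-1/7}$. In particular, $N_{U,H}(B)\lessapprox B$.*

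*Proof.* Choose representatives in $\mathcal T$ whose first seven coordinates are our fixed generators of ideals. They fall into $\lessapprox1$ boxes in which every $|\eta_j|_\nu$ is fixed up to a factor $2$.

Consider one box. Use capital letters for the norms of the variables, and put $U_*=U_1U_2U_3$ and $S_*=S_1S_2S_3$. For $\nu\in\mathcal S$, put
$$m_\nu=\max_{1\le i\le3}|x_i|_\nu,\qquad E_\nu=(\|\mathbf x\|_\nu|x_0x_4|_\nu)^{1/3},\qquad E=\prod_{\nu\in\mathcal S}E_\nu\ll BT^{-1/3}.$$
Since $|x_4|_\nu\ll m_\nu$ and $|x_0x_4^2|_\nu\le m_\nu^3$, we have
$$|x_0x_4|_\nu/m_\nu\ll E_\nu,\qquad |x_0x_4|_\nu^{1/2}\ll E_\nu. \tag{5.1}$$

*First bound.* Fix $s_0,\mathbf u,s_1,y_2,y_3$. Modulo $q_1$, the ratio $s_2/s_3$ is a root of $u_2y_2t^2-s_0us_1t+u_3y_3$. The leading coefficient and the discriminant are units modulo $q_1$, so there are $\lessapprox1$ roots.

At a place $\nu$, rescale this ratio to have size $1$. The relation $x_2-x_4+x_3=-x_1$ confines it to a set on which a quadratic polynomial, with coefficients of sizes $|x_2|_\nu,|x_4|_\nu,|x_3|_\nu$, is $O(|x_1|_\nu)$. This set is covered by $O(1)$ balls of measure $O(\epsilon_\nu)$, where $\epsilon_\nu=(|x_1|_\nu/m_\nu)^{1/2}$.

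If $|x_4|_\nu/m_\nu$ is below a suitable constant, we can take $\epsilon_\nu=|x_1|_\nu/m_\nu$ instead. Indeed, either $|x_1|_\nu\gg m_\nu$, or $|x_2|_\nu\asymp|x_3|_\nu\asymp m_\nu$ and the two roots are separated. In the remaining case $|x_4|_\nu\gg m_\nu$, we have $|x_0|_\nu\ll|x_1|_\nu$. In both cases, (5.1) gives $\epsilon_\nu|x_0x_4/x_1|_\nu\ll E_\nu$.

By Lemma 1, there are $\lessapprox1+S_2S_3Q_1^{-1}\prod_\nu\epsilon_\nu$ coprime pairs $(s_2,s_3)$. Since $s_0usy_2y_3/q_1=x_0x_4/x_1$, the box contains $\lessapprox S_0U_*S_1Y_2Y_3+E$ points. We may permute the indices, and the geometric mean of the three resulting first terms is
$$S_0U_*S_*^{1/3}(Nx_0)^{2/3}\ll U_*^{1/3}E .$$
So the box contains $\lessapprox U_*^{1/3}E$ points.

*Second bound.* Number the indices so that $Q_1$ is minimal. Then $Q_1\le U_*^{1/2}S_2S_3$. Fix $s_0,\mathbf u,\mathbf s$. Differences of solutions $\mathbf y$ lie in the lattice $\sum q_in_i=0$. Divide its coordinates by the $y_i$ of a fixed point of the box, and let $\lambda$ be its minimum. By Lemma 1, the number of solutions is
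$$\lessapprox1+\lambda^{-1}+Nx_0\prod_{\nu\in\mathcal S}\bigl(\max_i|q_iy_i|_\nu\bigr)^{-1}.$$
After summation over $s_0,\mathbf u,\mathbf s$, the first term gives $S_0U_*S_*\ll B/U_*$. The third gives $\lessapprox E$ by (5.1).

Suppose that the minimum is attained by a vector with a zero coordinate. Its other coordinates are then $q_j$ and $-q_i$, up to a unit. The total contribution of $\lambda^{-1}$ in this case is
$$\lessapprox\prod_{\nu\in\mathcal S}\frac{|x_0x_4|_\nu}{\max(|x_i|_\nu,|x_j|_\nu)} .$$
At each place, either the denominator is $\gg m_\nu$ or $|x_ix_j|_\nu\asymp|x_0x_4|_\nu$. So this product is $O(E)$ by (5.1).

In the other case, Lemma 2 bounds the number of $(s_0,\mathbf u,\mathbf s)$ whose minimum has order $\lambda$ by
$$\lessapprox\min\bigl(S_0U_*S_*,\ \lambda^2U_*^{1/2}N(x_0x_4/x_1)\bigr)\ll\lambda\,U_*^{-1/4}N(x_1x_2)^{1/2}.$$
The last step takes the geometric mean. Thus the box contains $\lessapprox E+BU_*^{-1/4}$ points.

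Use the first bound if $U_*\le T^{4/7}$, and the second bound otherwise. ∎

**Lemma 10.** *The number of $\boldsymbol\eta\in\mathcal T_1$ with $|\eta_j|_\nu\le B^{O(1)}$, $\mathbf x\preceq B$ and $N\gcd(\mathbf x)>T$ is $\lessapprox BT^{-1/2}$.*

*Proof.* No prime divides each of $x_0,\dots,x_4$ exactly once. Indeed, a prime dividing $x_4$ exactly once divides one of $s_1,s_2,s_3$, and its square then divides the corresponding $x_i$.

Hence $\mathbf x=g_1g_2\mathbf x'$, where $\mathbf x'$ is primitive, $g_1\mid x_0'\cdots x_4'$ and $g_2$ is squarefull. The point $x'\in U(K)$ and the element $g_2$ determine $\boldsymbol\eta$ up to $\lessapprox1$ choices. By Lemma 9, the total is
$$\lessapprox\sum_{g_2\text{ squarefull}}\frac B{\max(T,Ng_2)}\ll BT^{-1/2}. \qquad ∎$$

### 5.2. Setting up

For $\mathbf t\in\mathfrak a$, put $a_{\mathbf t}\boldsymbol\eta=([\exp t_j]\eta_j)_j$. This action preserves (3.1) and multiplies the measure $\varpi$ by $\exp(\deg\mathbf t)$. For a weight $w$ with compact support in $(\mathbf K^\times)^{10}$, define the density
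$$F_w(\mathbf t)=\exp(-\deg\mathbf t)\sum_{\boldsymbol\eta\in\mathcal T}w(a_{-\mathbf t}\boldsymbol\eta).$$
Translates and directional derivatives of $F_w$ are again of this form.

Let $\mathbf e^{(i)}\in\mathcal P$ give degree $1$ to $y_i$, degree $1/2$ to the two variables $s_j$ with $j\in\{1,2,3\}\setminus\{i\}$, and degree $0$ to all other coordinates. Let $\mathcal V$ be the finite set consisting of these three points and the vertices of $\mathcal P$.

**Lemma 11.** *Suppose that $\deg\mathbf t=\log B$ and that $\mathbf t/\log B$ tends to $\boldsymbol\tau\in\mathcal P$. Let $w$ be tame and supported on $\eta_j\simeq1$.*

1. *If all $\tau_j$ are positive, then $F_w(\mathbf t)=\mathfrak S\int w\,d\varpi+O(B^{-c})$.*
2. *There is $\mathbf e\in\mathcal V$, depending only on $\boldsymbol\tau$, such that $\partial_{\mathbf e}F_w(\mathbf t)\ll B^{-c}$.*

### 5.3. Application of Lemmas 2 and 4

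We now prove Lemma 11. Denote the scales $\exp t_j$ by $S_0,U_i,S_i,Y_i$, and put $Q_i=U_iS_i^2$. Number the indices so that $Q_1\lessapprox Q_2,Q_3$.

We have to estimate $\sum_{\mathcal T}W$. In part 1, $W(\boldsymbol\eta)=w(a_{-\mathbf t}\boldsymbol\eta)$. In part 2,
$$W(\boldsymbol\eta)=\frac{d}{dh}\Big|_{h=0}\exp(-h)\,w(a_{-\mathbf t-h\mathbf e}\boldsymbol\eta). \tag{5.2}$$
The function (5.2) has integral zero against any measure that $a_{h\mathbf e}$ multiplies by $\exp h$.

Solving (3.1) for $y_1$ turns $W$ into a function $W^\flat$ of nine variables, which is tame at the above scales. By Lemmas 8 and 10, (2.1) and (D), we may replace the sum by
$$\sum_{Nd\le T}\mu(d)\sum_{\boldsymbol\eta\in\mathcal T_1,\ d\mid\mathbf x}W(\boldsymbol\eta),\qquad T\approx1. \tag{5.3}$$
Split the inner sum into residue classes $\boldsymbol\eta^\circ$ which solve (3.1) modulo $d$.

**The case $S_0U_*\approx1$.** Only part 2 is concerned. Take $\mathbf e=\mathbf e^{(1)}$, so that $\int W^\flat ds_2\,ds_3=0$. Fix $s_0$ and $\mathbf u$, in $\lessapprox1$ ways, and take the $u_iy_i$ as new variables. Then (3.1) becomes (1.1) with $k=s_0u$. Apart from the pairwise coprimality of the $s_i$, all conditions are congruences to a modulus of norm $\lessapprox1$. The sum is small by Lemma 4.

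**The case $S_0U_*\ge B^c$.** Here we follow Le Boudec's method [LB]. Write $y_i=y_i^\circ+dy_i'$. Then $y_1'$ is integral exactly when $q_2y_2'+q_3y_3'$ lies in a certain class modulo $q_1$. Detect this with the additive characters modulo $q_1$.

For the non-trivial characters, apply Poisson summation in $y_2'$ and $y_3'$. The dual variables satisfy
$$0\ne h_i\preceq Q_1/Y_i,\qquad h_2q_3\equiv h_3q_2\pmod{q_1}.$$
They determine the character, and each pair contributes $\lessapprox Y_2Y_3/Q_1$. By Lemma 2, the total contribution is
$$\lessapprox S_0U_*S_1(Q_1+S_2S_3)\lessapprox S_0U_*^{3/2}S_*=\frac B{S_0^2U_*^{1/2}},$$
which is small.

The trivial character gives the sum of $W^\flat/Nq_1$ over the nine variables, subject only to their residue classes and to (3.2).

For part 2, let $\mathbf e$ be a vertex of the smallest face of $\mathcal P$ containing $\boldsymbol\tau$. Each variable moved by $a_{h\mathbf e}$ then has scale at least $B^c$. Fix those of the nine variables which are not moved. The Haar measure in the others, divided by $Nq_1$, is multiplied by $\exp h$ under $a_{h\mathbf e}$. So $W^\flat/Nq_1$ has integral zero in these variables, and the sum is small by Lemma 3(2).

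For part 1, apply Lemma 3(2) to all nine variables. Up to a small error, (5.3) equals
$$B\int w\,d\varpi\ \sum_{Nd\le T}\mu(d)\prod_{\mathfrak p\nmid d}\sigma'_\mathfrak p\prod_{\mathfrak p\mid d}\sigma''_\mathfrak p .$$
Here $(N\mathfrak p)^9\sigma'_\mathfrak p$ counts the solutions of (3.1) and (3.2) modulo $\mathfrak p$, and $(N\mathfrak p)^9\sigma''_\mathfrak p$ counts those with $\mathbf x\equiv0$.

For the latter solutions, one of the first seven coordinates vanishes and so does some $y_i$, while at least two of the $q_j$ are units. Hence $\sigma''_\mathfrak p\ll(N\mathfrak p)^{-2}$. Since $\sigma'_\mathfrak p-\sigma''_\mathfrak p=\sigma_\mathfrak p$, the sum over $d$ is $\mathfrak S+O(T^{-1/2})$. This last error is also covered by (D), which completes the proof of Lemma 11. ∎

### 5.4. Summation over the scales

We first restate Lemma 11(2) without sequences. Let $\mathcal W(R,J)$ be the set of smooth weights on $\mathbf K^{10}$ which:

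- are supported on $R^{-1}\le|\eta_j|_\nu\le R$;
- are invariant under translations of size at most $1/R$ at the finite places;
- have all derivatives of order at most $J$ bounded by $R$.

**Lemma 12.** *There is $\delta_0>0$ with the following property. Whenever $B=\exp(\deg\mathbf t)\ge1/\delta_0$, there is $\mathbf e\in\mathcal V$ such that*
$$|\partial_{\mathbf e}F_w(\mathbf t)|\le B^{-\delta_0}\qquad\text{for all }w\in\mathcal W(B^{\delta_0},1/\delta_0).$$

*Proof.* Suppose that this fails for $\delta_0=1/m$, for every $m\ge1$. We obtain a sequence of points $\mathbf t$ and, for each $\mathbf e\in\mathcal V$, a tame sequence of weights with $|\partial_{\mathbf e}F_w(\mathbf t)|\gtrapprox1$. The sums are non-empty, so $\exp t_j\gtrapprox1$ for all $j$. Along a subsequence, $\mathbf t/\log B$ therefore converges to a point of $\mathcal P$. This contradicts Lemma 11(2). ∎

Let $R$ be large. We choose three functions, each with derivatives of any fixed order bounded by a power of $R$.

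- A height $H_R=(1+O(1/R))H_{\mathcal S}$, obtained by mollifying $H_\nu/\|\cdot\|_\nu$ on $\mathbb P^3(K_\nu)$ at each infinite place.
- A smooth function $0\le h_R\le1$, equal to $1$ on $[2/R,1]$ and supported on $[1/R,1+1/R]$.
- A smooth function $0\le\Xi_R\le1$ of the $|\xi_i|_\nu$, $\nu\in\mathcal S$. It equals $1$ when all of them lie in $[1/R,R]$, and vanishes unless all lie in $[1/2R,2R]$.

Define the smoothed counting function
$$N_R(B)=\sum_{\boldsymbol\eta\in\mathcal T}\Xi_R(\boldsymbol\xi)\,h_R\Bigl(\frac{H_R(\mathbf x)}B\Bigr)\prod_{j=1}^7\Phi(\eta_j),\qquad G_R(L)=\exp(-L)\,N_R(\exp L).$$

**Lemma 13.** *There are a constant $A$ and polynomials $P_R$ of degree at most $6$ such that, uniformly for $L\ge A\log R$,*
$$G_R(L)=P_R(L)+O(\exp(-\delta_0L/2)).$$
*The coefficient of $L^6$ in $P_R$ tends to $c_{V,H}$ as $R\to\infty$.*

*Proof.* Fix $\beta\in C_c^\infty(\mathbb R^6)$ with integral $1$, and put
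$$w(\boldsymbol\eta)=\beta(\log N\eta_1,\dots,\log N\eta_6)\,\Xi_R(\boldsymbol\xi)\,h_R(H_R(\mathbf x))\prod_{j=1}^7\Phi(\eta_j).$$
Then
$$G_R(L)=\int_{\deg\mathbf t=L}F_w(\mathbf t)\,d\mathbf t .$$
Every $\mathbf e\in\mathcal V$ has degree $1$, so differentiating in $L$ amounts to applying $\partial_{\mathbf e}$ under the integral, for any $\mathbf e$ that we choose. With $n_0=\#\mathcal V$, this gives
$$G_R^{(n_0)}(L)=\int_{\deg\mathbf t=L}\Bigl(\prod_{\mathbf e\in\mathcal V}\partial_{\mathbf e}\Bigr)F_w(\mathbf t)\,d\mathbf t .$$

The weights obtained from $w$ by these derivatives lie in $\mathcal W(R^{O(1)},1/\delta_0)$. Suppose that $L\ge A\log R$, with $A$ large. At each $\mathbf t$, one factor of the product is the direction supplied by Lemma 12. So the integrand is at most $\exp(-\delta_0L)$ in absolute value, and its support has volume $O(L^6)$. Integrating $n_0$ times from infinity gives the stated estimate, with a polynomial $P_R$ of degree less than $n_0$.

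Now fix $R$. We claim that $F_w$ is bounded. If $\deg\mathbf t$ is large, take the direction $\mathbf e$ of Lemma 12, and apply that lemma to the weights $\exp(h)\,w\circ a_{h\mathbf e}$ for $0\le h\le1$. This gives
$$|F_w(\mathbf t)-F_w(\mathbf t-\mathbf e)|\le\exp(-\delta_0\deg\mathbf t).$$
Repeat until the degree is bounded. The errors form a convergent geometric series. On the support of $F_w$, all $t_j$ are bounded below, so the part of the support with bounded degree is compact. This proves the claim.

By Lemma 11(1) and dominated convergence,
$$\lim_{L\to\infty}\frac{G_R(L)}{L^6}=\lim_{L\to\infty}\int_{\deg\boldsymbol\tau=1}F_w(L\boldsymbol\tau)\,d\boldsymbol\tau=\operatorname{vol}(\mathcal P)\,\mathfrak S\int w\,d\varpi .$$
Thus $P_R$ has degree at most $6$, and this limit is its coefficient of $L^6$. By (4.2) and (4.3),
$$\int w\,d\varpi=\kappa^7\int_0^\infty h_R(t)\,dt\int_{\mathbf K^2}\frac{\Xi_R(\boldsymbol\xi)\,d\xi_2\,d\xi_3}{H_R(\xi_1\xi_2\xi_3,\xi_1,\xi_2,\xi_3)} .$$
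Let $R\to\infty$ and compare with (4.4). ∎

### 5.5. Conclusion

It remains to remove the smoothing. Put $T_\nu=\|\mathbf x\|_\nu^2/|x_0x_4|_\nu$, so that $T_\nu\gg1$. The equation of $V$ gives $T_\nu^{-2}\ll|\xi_i|_\nu\ll T_\nu$. A point of height $O(B)$ with $\Xi_R\ne1$, or with $H_R\le3B/R$, therefore satisfies $N(x_0x_4)\ll B^2R^{-1/2}$. By Lemmas 8 and 9, there is a constant $C$ such that
$$N_R\bigl(B\exp(-C/R)\bigr)\le N_{U,H}(B)\le N_R\bigl(B\exp(C/R)\bigr)+O_\varepsilon(B^{1+\varepsilon}R^{-1/14}). \tag{5.4}$$

For a large integer $m$, take $R=\exp(m/A)$ and write $P^{(m)}=P_R$. By Lemmas 9 and 13, $P^{(m)}\ll_\varepsilon\exp(\varepsilon m)$ on $[m,m+4]$. Since its degree is at most $6$, its derivative satisfies the same bound there. So (5.4) and Lemma 13 give some $\delta_1>0$ such that
$$\exp(-L)\,N_{U,H}(\exp L)=P^{(m)}(L)+O(\exp(-\delta_1m))\qquad(m+1\le L\le m+3). \tag{5.5}$$

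It follows that $P^{(m+1)}-P^{(m)}\ll\exp(-\delta_1m)$ on $[m+2,m+3]$. The coefficients of this difference are therefore $O(m^6\exp(-\delta_1m))$. Hence $P^{(m)}$ converges coefficientwise, at the same rate, to a polynomial $P$. By Lemma 13, $P$ has degree $6$ and leading coefficient $c_{V,H}>0$. Replacing $P^{(m)}$ by $P$ in (5.5) proves Theorem 1 with any $\delta<\delta_1$. ∎
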